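\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\newcommand{\dt}{\mathrm{dt}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\vars}{\mathrm{vars}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\mq}{\textsc{mq}}
\newcommand{\eq}{\textsc{eq}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}

\title{Learning Decision Trees by Decision Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Decision trees can be learned exactly in polynomial time from membership and equivalence queries, provided that the hypotheses need not be decision trees. For \emph{proper} learners, whose hypotheses are decision trees, the known negative results either rest on a complexity assumption or forbid membership queries. We determine the information-theoretic complexity of the proper problem. Let the cost of a learner be the larger of its number of queries and the size of its hypotheses. For targets of size $s$ over polynomially related numbers of variables, the optimal cost is $s^{\Theta(\log s/\log\log s)}$. The upper bound improves on the $s^{O(\log s)}$ bound known since 1995. The lower bound is unconditional and holds for randomized learners. It implies that (a) decision trees do not have polynomial certificates, (b) they are not properly learnable with polynomially many queries, whatever polynomial bounds the hypotheses, and (c) the running time of the classical quasi-polynomial learner is optimal up to a factor $O(\log\log s)$ in the exponent.
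\end{abstract}

\section{Introduction}

Exact learning from membership and equivalence queries goes back to \citet{Ang87,Ang88}. Two of its best-known successes are Angluin's algorithm for deterministic finite automata and the algorithm of \citet{Bsh93} for decision trees. Both run in polynomial time, but they differ in one respect. The first returns an automaton, whereas the second returns a depth-three formula.

A learner whose hypotheses are themselves decision trees is called \emph{proper}. Whether queries make efficient proper learning of decision trees possible has been asked repeatedly, in both the exact and the PAC model \citep{Bsh93,GLR99,MR02}; see \citet{KST23} for the history. For targets of size $s$ over $n$ variables, the best exact learner known to us is that of \citet{Sim95}, which builds on \citet{EH89}. Its running time, number of queries and hypothesis size are all $n^{O(\log s)}$. Under the uniform distribution, approximate proper learning is possible in almost polynomial time \citep{BLQT22}.

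Negative results are of two kinds. \citet{GLR99} proved that equivalence queries alone do not suffice for polynomial-time proper learning. With membership queries, the lower bounds are conditional. \citet{BB03} derived hardness of proper exact learning from hardness of minimization. \citet{KST23} showed that proper PAC learning with queries is NP-hard when the hypothesis has size at most $s$, and later extended this to size $O(s)$ \citep{KST24}. These results leave open the possibility that the only obstacle is computation, so that an unbounded learner could succeed with polynomially many queries and trees of polynomial size.

\citet{HPRW96} and \citet{Heg95} showed that such a learner exists for a class exactly when the class has \emph{polynomial certificates}. This means that whenever a function is far too complex for the class, a few of its values already show that it lies outside the class. For DNF formulas, \citet{HR05} proved unconditional lower bounds for hypotheses slightly larger than the target, and \citet{HKSS12} gave tight bounds for equivalence queries alone. To our knowledge, no superpolynomial unconditional bound was known for decision trees with both kinds of queries and hypotheses of arbitrary polynomial size.

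We show that decision trees do not have polynomial certificates, and we find the exact order of the exponent. When $n$ and $s$ are polynomially related, the least possible value of the maximum of the number of queries and the hypothesis size is
\[
s^{\Theta(\log s/\log\log s)}.
\]
The lower bound makes no assumption. The matching learner is efficient in queries and hypothesis size, but we make no claim about its running time.

Both bounds come from one question about randomized decision trees. Suppose that a total Boolean function is computed by a distribution over small trees with a \emph{very small} error on every input. How large can its smallest deterministic tree be? For constant error, \citet{CDMRS23} showed that the logarithm of the deterministic size is at most the fourth power of the logarithm of the randomized size, up to a factor polylogarithmic in $n$. We give matching upper and lower bounds in the range of errors that matters for learning.

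In \S\ref{sec:properties} we relate learning to this question. In \S\ref{sec:upper} we prove the upper bound, by pruning a single tree of the distribution. In \S\ref{sec:certificates} we construct a function that has large deterministic size and no small certificate. In \S\ref{sec:main} we derive the lower bound for learning and the main theorem. Proofs that are omitted from the text are given in full in the appendix.

\section{Preliminaries}

\subsection{Decision Trees}

We write $\log$ for the base-$2$ logarithm. A \emph{decision tree} over $n$ Boolean variables is a binary tree whose internal nodes query variables and whose leaves are labeled $0$ or $1$. Its \emph{size} is its number of leaves. We assume that no path queries a variable twice, since repeated queries can be removed without increasing the size. For $f:\{0,1\}^n\to\{0,1\}$, let $\dt(f)$ be the least size of a tree computing $f$. Let $\C_{n,s}$ be the class of functions with $\dt(f)\le s$. Listing the nodes of a tree in preorder shows that $|\C_{n,s}|\le(n+2)^{2s}$. Throughout, $n\ge1$ and $s\ge2$.

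A \emph{cube} is the set of inputs that extend a given partial assignment. We identify a node of a tree with the cube of inputs that reach it. Two cubes \emph{meet} if they intersect, that is, if no variable is fixed to opposite values by them.

\begin{example}[Checking a cube]\label{ex:cube}
To decide whether an input lies in a cube with $k$ fixed variables, query these variables one by one and stop at the first mismatch. This tree has depth $k$, but its size is only $k+1$.
\end{example}

A function $f$ is \emph{$(s,\delta)$-approximable} if there is a distribution over trees $T$ of size at most $s$ such that $\Pr_T[T(x)\ne f(x)]\le\delta$ for every input $x$. This property is inherited by the restriction of $f$ to any cube.

\subsection{Learning problems}

A learner knows $n$ and $s$ and interacts with a teacher who holds a target $g\in\C_{n,s}$. A \emph{membership query} (\mq) presents an input $x$ and is answered by $g(x)$. An \emph{equivalence query} (\eq) presents a decision tree $H$. It is answered by ``yes'' if $H$ computes $g$, and otherwise by an input, chosen by the teacher, on which $H$ and $g$ differ. The learner \emph{succeeds} when it receives the answer ``yes''. Its computation is not restricted.

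A \emph{$(q,h)$-learner} for $\C_{n,s}$ uses only hypotheses of size at most $h$, and succeeds within $q$ queries for every target and every teacher. Its \emph{cost} is $\max(q,h)$. We write $\Lambda(n,s)$ for the least cost of a learner for $\C_{n,s}$.

\begin{problem}[Polynomial query learnability]\label{prob:poly}
Is $\Lambda(n,s)$ bounded by a polynomial in $n$ and $s$?
\end{problem}

A set $X$ of inputs is an \emph{$s$-certificate} for $f$ if no tree of size at most $s$ agrees with $f$ on all of $X$.

\begin{problem}[Polynomial certificates]\label{prob:cert}
Is there a polynomial $p$ such that, for all $n$ and $s$, every $f$ over $n$ variables with $\dt(f)>p(n,s)$ has an $s$-certificate of size at most $p(n,s)$?
\end{problem}

As noted above, these two problems are equivalent. We answer both negatively by solving the following one.

\begin{problem}[Optimal cost]\label{prob:cost}
Determine the order of $\log\Lambda(n,s)$ when $n$ and $s$ are polynomially related.
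\end{problem}

\section{Properties of Approximable Functions}\label{sec:properties}

The three lemmas of this section are proved in Appendix~\ref{app:properties}. The first two are versions, for distributions over trees, of the certificate characterization of \citet{HPRW96} and \citet{Heg95}.

An approximable function of large size obstructs learning. A teacher can answer according to this function, and for a long time the answers will also be correct for some small tree.

\begin{lemma}[Obstruction]\label{lem:obstruction}
Let $f$ be an $(s,\delta)$-approximable function of $n$ variables with $\dt(f)>h$. For every randomized learner with hypotheses of size at most $h$, there are a target in $\C_{n,s}$ and a teacher for which it succeeds within $q$ queries with probability at most $q\delta$.
\end{lemma}

Conversely, if there is no such function then the halving algorithm can be carried out with trees.

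\begin{lemma}[Halving]\label{lem:halving}
Suppose that every $(s,\delta)$-approximable function of $n$ variables has $\dt(f)\le h$, where $0<\delta<1$. Then $\C_{n,s}$ has a $(q,h)$-learner with $q=O(\delta^{-1}s^2\log^2(n+2))$.
\end{lemma}

The third lemma is where we use that $f$ is total. It rests on counting minimal sensitive blocks, a notion due to \citet{Nis91}.

\begin{lemma}[Small cover]\label{lem:cover}
If $f$ is an $(s,\delta)$-approximable function of $n$ variables and $\delta\le 1/(8s(n+1))$, then $\{0,1\}^n$ is a union of at most $s(n+1)$ cubes, on each of which $f$ is constant.
\end{lemma}

\section{Learning with Smaller Hypotheses}\label{sec:upper}

In this section we fix $n$, $s$ and an integer $\lambda\ge2\ell$, and use the notation
\[
\ell=\lceil\log(s(n+1))\rceil,\qquad L=12\lambda,\qquad \delta=L^{-2L}.
\]
We show that every $(s,\delta)$-approximable function has a fairly small tree. The tree is built in rounds, each of which eliminates most of the $0$-cubes or most of the $1$-cubes of the cover from Lem.~\ref{lem:cover}. \citet{EH89} also turn a cover into a tree by eliminating cubes. Here a round is obtained by pruning one tree of the approximating distribution.

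We use the inequality of \citet{Har60}: if $R$ is a random subset of a finite set, with elements included independently, and two events are both preserved under enlarging $R$, then the probability of their intersection is at least the product of their probabilities.

\begin{lemma}[One round]\label{lem:round}
Let $f$ be $(s,\delta)$-approximable. For $c\in\{0,1\}$, let $\K_c$ be a nonempty indexed family of cubes on which $f$ equals $c$. There is a tree of size at most $s$ each of whose leaves, for at least one value of $c$, meets at most $(\ell/\lambda)|\K_c|$ members of $\K_c$.
\end{lemma}

\begin{proof}
Give each cube $C\in\K_c$ the weight $\mu(C)=1/|\K_c|$. Form a random subfamily $R$ of $\K_0\cup\K_1$ by including each $C$ independently with probability $1-e^{-\lambda\mu(C)}$. Then $\mathbb{E}|R|\le2\lambda$, and $R$ contains a member of a given subfamily $W$ with probability $1-e^{-\lambda\mu(W)}$.

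The \emph{overlay} of a sequence of distinct cubes is the input in which each variable has the value given to it by the first cube that fixes it, or $0$ if no cube does. Let $X(R)$ be the set of overlays of all sequences from $R$, including the empty sequence.

\emph{Choosing a tree.}
We have $\Pr[|R|\ge L]\le(2\lambda)^L/L!\le(e/6)^L\le2^{-L}$. If $|R|<L$ then $|X(R)|\le e\,L!\le L^L$. A tree drawn from the approximating distribution, independently of $R$, therefore errs somewhere on $X(R)$ with probability at most $2^{-L}+L^L\delta<1/(2s)$. Fix a tree $T$ of size at most $s$ with
\begin{equation}\label{eq:choice}
\Pr_R[\,T\text{ differs from $f$ somewhere on }X(R)\,]<\frac1{2s}.
\end{equation}

For a node $v$ of $T$, let $P(v)$ be the probability that some point of $X(R)$ reaches $v$. Let $W$ be a subfamily of cubes that all meet $v$. We claim that
\begin{equation}\label{eq:harris}
\Pr[\,X(R)\cap v\cap C\ne\emptyset\text{ for some }C\in W\,]\ \ge\ P(v)\bigl(1-e^{-\lambda\mu(W)}\bigr).
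\end{equation}
By Harris's inequality, with at least this probability there are both a sequence from $R$ whose overlay reaches $v$ and a cube $C\in R\cap W$. Move or add $C$ to the front of the sequence. This overwrites the variables fixed by $C$ and changes no others. The new overlay lies in $C$, and it still reaches $v$ because $C$ meets $v$. This proves \eqref{eq:harris}.

\emph{Pruning the tree.}
Let $\sigma(v)$ be the number of leaves under $v$. Call $v$ \emph{good} if $P(v)\ge\sigma(v)/s$. The root is good. Let $v$ be a good internal node that queries $x_j$, with children $v_0$ and $v_1$. Since $P(v_0)+P(v_1)\ge P(v)$, at least one child is good.

Suppose that $v_c$ is not good. Let $W_c(v)$ be the family of cubes that meet $v$ and fix $x_j$ to $c$. By \eqref{eq:harris},
\[
1-e^{-\lambda\mu(W_c(v))}\le\frac{P(v_c)}{P(v)}<\frac{\sigma(v_c)}{\sigma(v)},
\]
which rearranges to
\begin{equation}\label{eq:loss}
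\lambda\,\mu(W_c(v))<\ln\frac{\sigma(v)}{\sigma(v_{1-c})}.
\end{equation}
Define $T'$ by walking down $T$ from the root. If both children of the current node are good, make its query and follow the answer. Otherwise \emph{skip} the query and move to the good child. The leaves of $T'$ correspond to distinct good leaves of $T$, so $T'$ has size at most $s$.

\emph{Counting the surviving cubes.}
Consider a leaf $w'$ of $T'$ and the corresponding leaf $w$ of $T$. Let $1-c$ be the label of $w$, and let $W$ be the family of cubes in $\K_c$ that meet $w$. The tree $T$ errs on every point of $w$ that lies in a cube of $W$. Since $P(w)\ge1/s$, inequalities \eqref{eq:choice} and \eqref{eq:harris} give $1-e^{-\lambda\mu(W)}<1/2$. Hence $\mu(W)<1/\lambda$.

A cube that meets $w'$ but not $w$ first disagrees with the path to $w$ at a skipped query. It therefore belongs to the family in \eqref{eq:loss} for that query. The right-hand sides of \eqref{eq:loss} along a path sum to at most $\ln s$. So the cubes of $\K_c$ that meet $w'$ have total weight at most $(1+\ln s)/\lambda\le\ell/\lambda$.
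\end{proof}

\begin{theorem}\label{thm:derandomize}
Every $(s,\delta)$-approximable function $f$ of $n$ variables satisfies
$\dt(f)\le s^{\,1+2\ell/\log(\lambda/\ell)}$.
\end{theorem}

\begin{proof}
Since $\delta\le2^{-\ell-3}$, Lem.~\ref{lem:cover} gives a cover by at most $2^\ell$ cubes on which $f$ is constant. Start with the one-leaf tree. In each round, consider every leaf $E$ on which $f$ is not constant. Cubes of both values meet $E$. Apply Lem.~\ref{lem:round} to the restriction of $f$ to $E$ and to the intersections of these cubes with $E$, and replace $E$ by the resulting tree.

Consider the number of $0$-cubes meeting a leaf times the number of $1$-cubes meeting it. This product starts at no more than $2^{2\ell}$, and each round multiplies it by at most $\ell/\lambda$. It is at least $1$ while $f$ is not constant on the leaf. So there are at most $1+2\ell/\log(\lambda/\ell)$ rounds, and each multiplies the size by at most $s$.
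\end{proof}

Together with Lem.~\ref{lem:halving}, this gives a trade-off between queries and hypothesis size.

\begin{corollary}\label{cor:upper}
For every integer $\lambda\ge2\ell$, the class $\C_{n,s}$ has a $(q,h)$-learner with
\[
q=2^{O(\lambda\log\lambda)}\qquad\text{and}\qquad h=s^{\,1+2\ell/\log(\lambda/\ell)}.
\]
In particular, for every fixed $\varepsilon>0$, there is a learner with $q=2^{O(\ell^{1+\varepsilon}\log\ell)}$ and $h=s^{O(\ell/\log\ell)}$.
\end{corollary}

\section{Decision Trees Do Not Have Polynomial Certificates}\label{sec:certificates}

We now show that the size bound in Thm.~\ref{thm:derandomize} cannot be improved beyond the constant in the exponent when $\lambda=\lceil\ell^{3/2}\rceil$, even if the error is made much smaller.

\begin{theorem}\label{thm:separation}
For every sufficiently large $m$ there is a total function $f_m$ of at most $2^{4m}$ variables such that
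\begin{enumerate}
\item $f_m$ is $\bigl(2^{48m},\,2^{-m^2/(3\log m)}\bigr)$-approximable, and
\item $\dt(f_m)\ge2^{\lfloor m^2/\log m\rfloor}$.
\end{enumerate}
\end{theorem}

The function is a union of $2^{O(m)}$ named cubes. A small tree can compute it once the name of the only possible cube is known. The name is stored in many memory cells, in the manner of the cheat sheets of \citet{ABK16}. To find a cell that is sure to be right, a tree needs a violated constraint of a certain unsatisfiable system. Every input violates almost all the constraints, so a randomized tree finds one quickly. An adversary, however, can hide all violations from a deterministic tree for a long time.

Throughout the section, $m$ is sufficiently large, $b=3m$ and $d=\lfloor m^2/\log m\rfloor$.

\subsection{A system of tests}

Let $Y=\{y_{i,j}:1\le i\le b,\ 1\le j\le2^m\}$ be a set of variables. A \emph{test} consists of $b$ literals, the $i$-th of which is on one of the variables $y_{i,1},\dots,y_{i,2^m}$. An assignment \emph{passes} the test if it makes at most seven of these literals true, and \emph{fails} it otherwise. For a set $I$ of tests, $\vars(I)$ is the set of variables that occur in them.

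\begin{lemma}[Tests]\label{lem:tests}
There is an indexed family of $2^{2m}$ tests such that
\begin{enumerate}
\item every assignment to $Y$ passes fewer than $b2^m$ of them, and
\item $|\vars(I)|\ge(b-3)|I|$ for every set $I$ of at most $m^3$ of them.
\end{enumerate}
\end{lemma}

Fix such a family. The second property lets an adversary pass any few tests, provided that it commits to some extra variables in advance. This closure method is standard in proof complexity \citep{BW01,AR01,BGMT12}; we prove the version that we need.

\begin{lemma}[Closure]\label{lem:closure}
To every $S\subseteq Y$ with $|S|\le m^2$ one can assign a set $\cl(S)$ of at most $|S|$ tests, with $\cl(S)\subseteq\cl(S')$ whenever $S\subseteq S'$, so that the following holds for $D(S)=S\cup\vars(\cl(S))$.

Let $\alpha$ be an assignment to $D(S)$ and at most one further variable that passes all tests in $\cl(S)$. Let $I$ be a set of at most $m^2$ tests. Then $\alpha$ extends to an assignment to $Y$ that passes all tests in $I$.
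\end{lemma}

Both lemmas are proved in Appendix~\ref{app:certificates}. Note that $|D(S)|\le(b+1)|S|$.

\subsection{Constructing the function}

A \emph{witness} $Q$ is a test together with eight of its literals. It is \emph{true} under an assignment if all eight literals are. Thus an assignment fails a test exactly when some witness of that test is true. There are at most $2^{2m}b^8$ witnesses.

A \emph{name} is a string in $\{0,1\}^{33m}$. The variables of $f_m$ are the following:
\begin{itemize}
\item the variables in $Y$;
\item for every witness $Q$, a block $u_Q$ of $m$ \emph{address variables};
\item for every witness $Q$ and every $w\in\{0,1\}^m$, a \emph{cell} $z_{Q,w}$ of $33m$ variables, which holds a name.
\end{itemize}
There are at most $2^{4m}$ variables in all.

A \emph{pattern} $\pi$ is a partial assignment to $Y$ and the address variables. It \emph{claims} the cell $z_{Q,w}$ if it falsifies none of the eight literals of $Q$, and the values it gives to variables of $u_Q$ agree with $w$. We will choose a pattern $\pi_a$ for each name $a$. The cube $C_a$ consists of the inputs that extend $\pi_a$ and hold $a$ in every cell claimed by $\pi_a$. We define
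\[
f_m(x)=1\iff x\in C_a\text{ for some name }a.
\]
The definition has the following immediate consequence.
\begin{equation}\label{eq:lookup}
\text{If $x\in C_a$, $Q$ is true under $x$, and $u_Q=w$ in $x$, then $z_{Q,w}=a$ in $x$.}
\end{equation}

The patterns must be varied enough for some cube to survive the queries of a deterministic tree. A \emph{demand} is a tuple $(A,\tau,U,Z)$ in which
\begin{itemize}
\item $A\subseteq Y$ has at most $(b+1)d$ elements, and $\tau$ assigns at most $2d/m$ variables of $Y$;
\item $U$ is a set of at most $d$ address variables, and $Z$ is a set of at most $d$ cells;
\item for each $z_{Q,w}\in Z$, either $\tau$ falsifies one of the eight literals of $Q$, or $U$ contains fewer than $m/2$ variables of $u_Q$.
\end{itemize}
A pattern \emph{fulfills} the demand if it extends $\tau$, assigns no variable of $(A\setminus\dom\tau)\cup U$, and claims no cell of $Z$.

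\begin{lemma}[Patterns]\label{lem:patterns}
The patterns $\pi_a$ can be chosen so that every demand is fulfilled by at least one of them.
\end{lemma}

Sparse random patterns have this property; the proof is in Appendix~\ref{app:certificates}. Fixing such patterns completes the definition of $f_m$.

\subsection{Proving the separation}

\begin{proposition}\label{prop:random}
The function $f_m$ is $\bigl(2^{48m},\,2^{-m^2/(3\log m)}\bigr)$-approximable.
\end{proposition}

\begin{proof}
Choose $r=\lfloor m/\log m\rfloor$ tests independently and uniformly. The tree for this choice works in two stages.

In the first stage it goes through the chosen tests in turn. It queries the variables of a test until it has seen eight true literals or has exhausted the test. It stops at the first true witness $Q$ that it finds. If the input passes all $r$ tests, it outputs $0$.

In the second stage it reads $u_Q$, obtaining a string $w$, and then reads $z_{Q,w}$, obtaining a name $a$. It outputs $1$ exactly when the input lies in $C_a$, which it checks as in Ex.~\ref{ex:cube}.

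The outcome of one test is determined by the set of at most eight true literals seen. So a test has at most $(b+1)^8\le m^9$ outcomes, and the first stage has at most $m^{9r}\le2^{9m}$. The size of the tree is at most
\[
2^{9m}\cdot2^m\cdot2^{33m}\cdot(2^{4m}+1)\le2^{48m}.
\]
The tree never outputs $1$ on an input outside all the cubes. By \eqref{eq:lookup}, it outputs $1$ on an input in some $C_a$ whenever it finds a true witness. Hence it errs only if the input passes all $r$ tests. By Lem.~\ref{lem:tests} this has probability at most $(b2^{-m})^r\le2^{-m^2/(3\log m)}$.
\end{proof}

The lower bound is an adversary argument in the style of \citet{PI00}. The adversary can afford either answer at $d$ queries on every path.

\begin{proposition}\label{prop:deterministic}
$\dt(f_m)\ge2^d$.
\end{proposition}

\begin{proof}
Let $T$ compute $f_m$. We walk down $T$ while maintaining a set $S\subseteq Y$ and an assignment $\alpha$ to $D(S)$ that passes all tests in $\cl(S)$. Initially both are empty.

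At a node that queries a variable of $D(S)$, we answer according to $\alpha$. Every other internal node is \emph{free}, and there we may give either answer. If a free node queries $y\in Y$ and we answer $c$, we update the state as follows. By Lem.~\ref{lem:closure}, $\alpha\cup\{y\mapsto c\}$ has an extension that passes all tests in $\cl(S\cup\{y\})$. We fix one such extension, add $y$ to $S$, and let $\alpha$ be the restriction of the extension to the new $D(S)$. The new $\alpha$ extends the old one. Thus all answers given on $Y$ are recorded in $\alpha$.

We claim that a walk that has passed fewer than $d$ free nodes is not at a leaf. The proposition follows, since the $2^d$ ways of answering at the first $d$ free nodes then lead to disjoint subtrees.

Let $v$ be the node reached by such a walk. Let $U$ be the set of address variables queried so far, and let $Z$ be the set of cells in which some variable has been queried. Each of $S$, $U$ and $Z$ has fewer than $d$ elements. We show that $f_m$ takes both values on $v$.

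\emph{The value $0$.}
Extend the answers arbitrarily to all of $Y$ and all address variables. This assignment fails more than $2^{2m}-b2^m>d+1$ tests. So there are two distinct true witnesses $Q$ and $Q'$, neither of which has a cell in $Z$. Write different names in the cells addressed by $u_Q$ and $u_{Q'}$, and complete the input consistently with the answers. By \eqref{eq:lookup} it lies in no $C_a$.

\emph{The value $1$.}
Call a witness $Q$ \emph{heavy} if $U$ contains at least $m/2$ variables of $u_Q$. There are at most $2d/m$ heavy witnesses. By Lem.~\ref{lem:closure}, $\alpha$ has an extension $\alpha^*$ that passes the tests of all of them. In each heavy witness choose a literal that is false under $\alpha^*$, and let $\tau$ be the restriction of $\alpha^*$ to the variables of the chosen literals. Then $(D(S),\tau,U,Z)$ is a demand, so some $\pi_a$ fulfills it.

On $D(S)$, the pattern $\pi_a$ assigns only variables of $\tau$, and there it agrees with $\alpha$. It assigns no variable of $U$ and claims no cell of $Z$. Hence $C_a$ contradicts no answer, and so it meets $v$.
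\end{proof}

Props.~\ref{prop:random} and~\ref{prop:deterministic} prove Thm.~\ref{thm:separation}. By a union bound, an $(s,\delta)$-approximable function has no $s$-certificate with fewer than $1/\delta$ points. Taking $s=2^{48m}$ answers Problem~\ref{prob:cert}.

\begin{corollary}\label{cor:certificates}
For infinitely many $s$ there is a function $f$ of at most $s$ variables such that $\dt(f)$ and the size of every $s$-certificate for $f$ are both $s^{\Omega(\log s/\log\log s)}$. In particular, decision trees do not have polynomial certificates.
\end{corollary}

\section{Decision Trees Are Not Properly Learnable with Polynomially Many Queries}\label{sec:main}

It remains to combine the two bounds.

\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$, let $s$ be sufficiently large, and let $s^{\varepsilon}\le n\le s^{1/\varepsilon}$. Then
\[
\Lambda(n,s)=s^{\Theta(\log s/\log\log s)},
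\]
where the constants depend only on $\varepsilon$. The lower bound also holds for randomized learners that are only required to succeed with probability $1/2$.
\end{theorem}

\begin{proof}
We have $\ell=\Theta(\log s)$. Cor.~\ref{cor:upper} with $\lambda=\lceil\ell^{3/2}\rceil$ gives a learner with $2^{O(\ell^{3/2}\log\ell)}$ queries and hypotheses of size $s^{O(\ell/\log\ell)}$. Both quantities are $s^{O(\log s/\log\log s)}$.

For the lower bound, let $m=\lfloor\min(\frac14\log n,\frac1{48}\log s)\rfloor$, so that $m=\Theta(\log s)$. View $f_m$ as a function of $n$ variables by adding irrelevant ones. This affects neither part of Thm.~\ref{thm:separation}. By Lem.~\ref{lem:obstruction}, a learner whose hypotheses have size less than $2^{\lfloor m^2/\log m\rfloor}$ needs at least $\frac12\cdot2^{m^2/(3\log m)}$ queries to succeed with probability $1/2$.
\end{proof}

This answers Problems~\ref{prob:poly} and~\ref{prob:cost}. A learner must ask its queries and write down its trees, so its running time is at least its cost.

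\begin{corollary}
For $n=s$, every proper exact learner for $\C_{n,s}$ with \mq\ and \eq\ takes time $s^{\Omega(\log s/\log\log s)}$. Hence the $n^{O(\log s)}$ time bound of \citet{Sim95} is optimal up to a factor $O(\log\log s)$ in the exponent.
\end{corollary}

\section{Conclusion}

We studied exact learning of decision trees by learners that may ask membership queries but must conjecture decision trees. The optimal cost is $s^{\Theta(\log s/\log\log s)}$, so the gap between this problem and Bshouty's polynomial-time algorithm would remain even if $\mathrm{P}=\mathrm{NP}$. The same quantity is the worst-case deterministic size of a total function of $\mathrm{poly}(s)$ variables that has randomized trees of size $s$ with error $2^{-(\log s)^{\beta}}$, for any fixed $1<\beta<2$.

Our results concern the exact model only. In the PAC model polynomially many examples suffice for proper learning, so any obstacle there is computational. We leave open whether the cost of Thm.~\ref{thm:main} can also be achieved as a running time, and whether it can be achieved with equivalence queries alone.

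\appendix

\begin{center}{\large Proofs Appendix}\end{center}

\section{Complete Proofs for Section~\ref{sec:properties}}\label{app:properties}

\begin{proof}[Proof of Lem.~\ref{lem:obstruction}]
For a tree $H$ of size at most $h$, let $x_H$ be the lexicographically first input on which $H$ differs from $f$. It exists because $\dt(f)>h$. The teacher for a target $g$ answers an \eq\ on $H$ by $x_H$ whenever $H(x_H)\ne g(x_H)$, and in any fixed legal way otherwise.

Fix the learner's random choices. Consider the first $q$ queries of the run in which every \mq\ is answered according to $f$ and every \eq\ on $H$ is answered by $x_H$. Let $X$ be the set of at most $q$ inputs that occur in this run as membership queries or counterexamples. If $g$ agrees with $f$ on $X$, then the run with the teacher for $g$ is the same, and the learner does not succeed within $q$ queries.

Draw $g$ from the approximating distribution. Since $X$ does not depend on $g$, they agree on $X$ with probability at least $1-q\delta$. So the success probability, averaged over $g$ and the learner's choices, is at most $q\delta$. Some fixed $g$ attains at most this average.
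\end{proof}

\begin{proof}[Proof of Lem.~\ref{lem:halving}]
The learner maintains the set $V\subseteq\C_{n,s}$ of functions consistent with all answers so far. In each round, let $f$ be the pointwise majority of $V$, with ties broken arbitrarily. Finding an input on which the target differs from $f$ removes at least half of $V$.

If $\dt(f)\le h$, the learner asks an \eq\ with a tree for $f$. It either succeeds or obtains such an input.

Otherwise $f$ is not $(s,\delta)$-approximable. By the minimax theorem, there is a distribution on inputs under which every member of $\C_{n,s}$ differs from $f$ with probability greater than $\delta$. Draw $k=\lceil\delta^{-1}\ln|\C_{n,s}|\rceil$ independent points from it. The probability that some member of $\C_{n,s}$ agrees with $f$ on all of them is at most $|\C_{n,s}|(1-\delta)^k<1$. So $f$ has an $s$-certificate of size at most $k$. The learner asks an \mq\ on each point of such a certificate, and the target differs from $f$ on one of them.

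The target always remains in $V$, so there are at most $1+\log|\C_{n,s}|$ rounds. Each uses at most $k$ queries, and $\log|\C_{n,s}|\le2s\log(n+2)$.
\end{proof}

\begin{proof}[Proof of Lem.~\ref{lem:cover}]
Fix an input $x$, and write $x^B$ for $x$ with the variables in $B$ flipped. Let $\mathcal{B}$ be the family of inclusion-minimal sets $B$ with $f(x^B)\ne f(x)$. We first show that $|\mathcal{B}|\le2s$.

Say that a tree $T$ \emph{respects} $B\in\mathcal{B}$ if it agrees with $f$ on $x^B$ and on all $n$ neighbors of $x^B$. By minimality, flipping any variable of $B$ in $x^B$ changes the value of $f$. So if $T$ respects $B$, the path of $x^B$ queries every variable of $B$. Suppose that $T$ respects $B$ and $B'$, and that $x^B$ and $x^{B'}$ reach the same leaf. Then these inputs agree on $B$ and on $B'$, which forces $B=B'$. Hence a tree of size at most $s$ respects at most $s$ sets. A tree from the approximating distribution respects each set with probability at least $1-(n+1)\delta\ge1/2$. Taking expectations gives $|\mathcal{B}|\le2s$.

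It follows that, with probability at least $1-(2s+1)\delta\ge1/2$, the tree is correct on $x$ and on every $x^B$ with $B\in\mathcal{B}$. In that case $f$ is constant on the leaf of $x$. Indeed, if this leaf contained an input $x^{B'}$ with $f(x^{B'})\ne f(x)$, it would contain $x^B$ for some $B\in\mathcal{B}$ with $B\subseteq B'$. The tree would then give $x$ and $x^B$ the same label.

Now draw $n+1$ trees independently. A given input fails to lie in a leaf on which $f$ is constant, in all of them, with probability at most $2^{-(n+1)}$. By a union bound over the $2^n$ inputs, for some choice of the trees such leaves cover $\{0,1\}^n$. There are at most $s(n+1)$ of them.
\end{proof}

\section{Complete Proofs for Section~\ref{sec:certificates}}\label{app:certificates}

\begin{proof}[Proof of Lem.~\ref{lem:tests}]
Choose the variable and the sign of every literal of every test independently and uniformly.

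A fixed assignment passes the tests independently, each with probability at most $(b+1)^72^{-b}\le2^{-2m}$. Let $k=b2^m=|Y|$. The probability that it passes at least $k$ tests is at most $\binom{2^{2m}}{k}2^{-2mk}\le1/k!$. So the first property fails with probability at most $2^k/k!=o(1)$.

For the second property, fix a set $I$ of $i$ tests, where $1\le i\le m^3$, and reveal its $bi$ variables one at a time. Each repeats an earlier one with conditional probability at most $i2^{-m}$. The probability of at least $3i$ repetitions is at most
\[
\binom{bi}{3i}(i2^{-m})^{3i}\le(bm^32^{-m})^{3i}.
\]
There are at most $2^{2mi}$ choices of $I$. So the second property fails with probability at most $\sum_{i\ge1}\bigl((bm^3)^32^{-m}\bigr)^i=o(1)$.
\end{proof}

\begin{proof}[Proof of Lem.~\ref{lem:closure}]
Say that a set $J$ of tests is \emph{held} by $S$ if every $t\in J$ has at least seven variables in $S\cup\vars(J\setminus\{t\})$.

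Suppose that $J$ is held by $S$ and $|J|\le m^3$. We show that $|J|\le|S|$. Let $k_y$ be the number of tests of $J$ in which the variable $y$ occurs. By Lem.~\ref{lem:tests},
\[
\sum_{y\in\vars(J)}(k_y-1)=b|J|-|\vars(J)|\le3|J|.
\]
So the variables with $k_y\ge2$ have at most $6|J|$ occurrences in $J$. The variables of $S$ with $k_y=1$ have at most $|S|$. Since $J$ is held, $7|J|\le6|J|+|S|$, as required.

The empty set is held, and the union of two held sets is held. If both have size at most $m^3$, then each has size at most $|S|\le m^2$, so their union again has size at most $m^3$. Hence there is a held set of size at most $m^3$ that contains all the others. Define $\cl(S)$ to be this set. It has at most $|S|$ elements. It is monotone in $S$, because a set held by $S$ is held by every superset of $S$.

We prove the extension property by induction on $|I\setminus\cl(S)|$. If this number is $0$, any extension of $\alpha$ will do. Otherwise let $J=I\cup\cl(S)$. This set has at most $2m^2\le m^3$ elements and strictly contains $\cl(S)$, so it is not held by $S$. Thus some $t\in J$ has at most six variables in $S\cup\vars(J\setminus\{t\})$. Since $\cl(S)$ is held, $t\notin\cl(S)$.

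By induction, $\alpha$ has an extension that passes all tests of $I\setminus\{t\}$, and hence all tests of $J\setminus\{t\}$. We have $D(S)\subseteq S\cup\vars(J\setminus\{t\})$, and $\alpha$ assigns at most one variable outside $D(S)$. So at most seven variables of $t$ lie in $\dom\alpha\cup\vars(J\setminus\{t\})$. Reset the other variables of $t$ so that their literals in $t$ are false. The result still extends $\alpha$ and passes $J\setminus\{t\}$, and it also passes $t$.
\end{proof}

\begin{proof}[Proof of Lem.~\ref{lem:patterns}]
Let $p=m^{-2}$ and $\eta=(12\ln m)/m$. Choose a random pattern by treating all variables independently. Each variable of $Y$ is assigned with probability $p$, each address variable is assigned with probability $\eta$, and assigned values are uniform.

Fix a demand $(A,\tau,U,Z)$ and consider the following three events. We use $d\le m^2/\log m$, and $1-\xi\ge e^{-2\xi}$ for $0\le\xi\le1/2$.
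\begin{enumerate}
\item The pattern extends $\tau$ and assigns no variable of $A\setminus\dom\tau$. This has probability at least
\[
(p/2)^{2d/m}(1-p)^{(b+1)d}\ge2^{-6m}\cdot2^{-m}.
\]
\item The pattern assigns no variable of $U$. This has probability at least $e^{-2\eta d}\ge2^{-24m}$.
\item For every $z_{Q,w}\in Z$ such that $U$ contains fewer than $m/2$ variables of $u_Q$, the pattern contradicts $w$ on some variable of $u_Q$ outside $U$. For one cell this fails with probability at most $(1-\eta/2)^{m/2}\le e^{-\eta m/4}=m^{-3}$. Since $|Z|\le m^2$, the event has probability at least $1/2$.
\end{enumerate}
These events depend on disjoint sets of variables, so they all occur with probability at least $2^{-32m}$. When they do, the pattern fulfills the demand. Indeed, each cell of $Z$ is unclaimed either by the third event or because $\tau$ falsifies a literal of its witness.

Choose the $2^{33m}$ patterns $\pi_a$ independently in this way. A given demand is fulfilled by none of them with probability at most $\exp(-2^m)$. A demand is a list of $O(m^3)$ items, each from a set of size $2^{O(m)}$, so there are $2^{O(m^4)}$ demands. For large $m$, a union bound shows that with positive probability all of them are fulfilled.
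\end{proof}

\end{document}
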